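\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\sT}{\mathsf{T}}
\newcommand{\Te}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\pge}{\succcurlyeq}

\title{\bf A polynomial upper bound for the mixing time of edge flips on triangulations of any genus}
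\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the edge flip Markov chain on rooted triangulations with $n$ edges of the closed orientable surface of genus $g$. We show that its spectral gap is at least $n^{-C}$ and its mixing time at most $n^{C}$, where $C$ is an absolute constant. The genus is arbitrary, and may be proportional to $n$. The proof writes the uniform measure as a mixture of K\"ahler volumes on the moduli space of curves. A complex Monge--Amp\`ere equation then turns the logarithmic Teichm\"uller diameter of the thick part of that space into a polynomial isoperimetric inequality.
\end{abstract}

\section{Introduction}

This paper is about the number of random edge flips needed to randomise a triangulation of a surface, when the genus may grow with the size of the triangulation.

To flip an edge is to erase it and draw the other diagonal of the quadrilateral left behind. The best known Markov chain built on this move is Aldous' walk on triangulations of a convex polygon \cite{Ald}. Polynomial bounds for its mixing time were found in \cite{MRS,MT} and have since been improved in \cite{EF,AFST}.

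On closed surfaces, random flips have been used to simulate two-dimensional quantum gravity since the 1980s \cite{KKM}, but rigorous estimates are much more recent. Budzinski \cite{Bud} proved a lower bound of order $n^{5/4}$ for the mixing time on triangulations of the sphere. Caraceni and Stauffer \cite{CS} bounded the relaxation time of flips on quadrangulations of the sphere by $O(n^{11/2})$, and Caraceni \cite{Car} obtained the same bound for edge rotations on general planar maps. Her canonical paths dismantle one map while growing another beside it, with a single face separating the two. They are efficient because a random planar map has such a bottleneck with a probability that is only polynomially small.

The geometry is different when the genus is large. Uniform triangulations whose genus is proportional to their size are hyperbolic and have no macroscopic bottlenecks \cite{BL,BCL}, so paths of this kind would have to pass through very unlikely states. Short flip paths do exist in every genus \cite{DP}, but this alone says little about mixing. For a related chain, on gluings of the sides of a polygon, Gross and \v{S}arkovi\'c \cite{GS} proved polynomial mixing in each fixed genus; the exponent in their conductance bound grows linearly with the genus. We know of no earlier bound for uniform triangulations that covers all sizes and genera.

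Let $\sT_{n,g}$ be the set of rooted triangulations of genus $g$ with $n$ edges, loops and multiple edges being allowed. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n$ and $g$ with $|\sT_{n,g}|\geq 2$, the spectral gap $\gamma_{n,g}$ of the edge flip Markov chain on $\sT_{n,g}$ satisfies
$$\gamma_{n,g}\geq n^{-C},$$
and the total variation mixing time of the chain, from any initial triangulation, is at most $n^{C}$.
\end{theorem}

We do not obtain an explicit exponent, and the true order of the mixing time remains to be determined. The method is also specific to triangulations: it does not treat edge rotations on general maps.

The proof gives the edges independent exponential weights, and calls the total weight around a vertex its perimeter. By the work of Strebel and Kontsevich \cite{Str,Kon}, a weighted triangulation with given perimeters is a point of the moduli space of curves, distributed according to a symplectic volume. We use the fact that this symplectic form is K\"ahler. If a set of triangulations had a very small boundary, the solution of a suitable Monge--Amp\`ere equation would be close to $-M$ on the set and close to $0$ off it, with $M$ very large. However, a quasi-plurisubharmonic function cannot change its order of magnitude faster than exponentially in the Teichm\"uller distance, and Rafi and Tao \cite{RT} proved that the thick part of moduli space has diameter $O(\log n)$. This settles the problem at fixed perimeters. To move the perimeters we use an estimate on intersection numbers from a recent preprint of Guo, Yang and Zagier \cite{GYZ}, followed by elementary canonical paths.

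The idea of controlling a K\"ahler Laplacian through an auxiliary Monge--Amp\`ere equation is taken from Guo, Phong and Sturm \cite{GPS}; see also \cite{GT,Cao}. In those works the dimension is fixed, while here it is of order $n$ and every estimate must be polynomial in it.

Section~\ref{sec:tri} defines the chain and introduces weighted triangulations. Section~\ref{sec:kahler} describes their K\"ahler geometry, and Section~\ref{sec:iso}, the heart of the paper, proves the isoperimetric inequality at fixed perimeters. Section~\ref{sec:per} deals with the perimeters, and Section~\ref{sec:final} proves Theorem~\ref{main}.

\section{Triangulations, edge flips and edge weights}\label{sec:tri}

\begin{df}
A \emph{triangulation} of genus $g$ is a connected multigraph embedded in the closed oriented surface of genus $g$ so that every face is a disc of degree $3$, considered up to orientation-preserving homeomorphisms. It is \emph{rooted} if it has a distinguished oriented edge.
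\end{df}

We write $v$ for the number of vertices, so that $n=6g-6+3v$, and we set $N=3g-3+v=(n-v)/2$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. We write $a\ple b$ if $a\leq n^Cb$, and say that $a$ and $b$ are \emph{comparable} if $a\ple b\ple a$. The chain is irreducible, and there are finitely many cases of bounded size, so we may and do assume that $n$ is large.

\subsection{The edge flip chain and the role of the root}

An edge $e$ of $t\in\sT_{n,g}$ is \emph{flippable} if it borders two distinct faces. In that case $t^{e,+}$ and $t^{e,-}$ are obtained by rotating $e$ clockwise or counterclockwise by one corner inside the quadrilateral formed by those faces; the direction matters only if $e$ is the root. Otherwise we set $t^{e,\pm}=t$. The edge flip chain has transition probabilities
$$P(t,t')=\frac1{3n}\sum_{e}\big(\one_{t'=t^{e,+}}+\one_{t'=t^{e,-}}+\one_{t'=t}\big).$$
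These are symmetric, so the uniform measure is reversible. Forgetting the root gives a reversible chain on unrooted triangulations, with stationary law $\pi(T)\propto1/|\operatorname{Aut}T|$ and spectral gap $\bar\gamma_{n,g}$.

It is sometimes convenient to \emph{label} the oriented edges by $\pm1,\dots,\pm n$, with opposite labels on the two orientations of an edge. A labelled triangulation is determined by its faces, which partition the labels into cyclically ordered triples. There are thus at most $(2n)!$ of them, and forgetting the labels of a uniform one gives $\pi$.

We also regard edges as isotopy classes of arcs on a fixed surface with $v$ marked points. We use the following classical fact \cite{Hat}, which includes irreducibility of the unrooted chain:
\begin{equation}\label{hatcher}
\text{two triangulations containing a given set of arcs are joined by flips of the other arcs.}
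\end{equation}

\begin{lemma}\label{root}
The rooted chain is irreducible, and $\gamma_{n,g}\pge\bar\gamma_{n,g}$.
\end{lemma}

\begin{proof}
The following changes of root take a bounded number of flips and leave the unrooted triangulation unchanged.
\begin{itemize}
\item A flippable root is reversed by flipping it twice.
\item The two diagonals of a pentagon made of three distinct faces are exchanged by five flips. Hence the root can be moved between any two flippable edges of one face. Indeed, either they are the diagonals of such a pentagon, or they border the same two faces, and then each of them forms such a pentagon with the third edge of the face.
\item If the root is not flippable, it lies inside a loop. Flipping the loop makes the root flippable. We move the root to the flipped loop by the previous item, and undo the first flip.
\end{itemize}
Since the dual graph is connected, these changes connect the at most $2n$ rootings of any $T$. A given flip lies on at most $n^C$ flip paths of bounded length. Writing $\mathcal D$ for the Dirichlet form of the chain, we get $\E\Var(f\mid T)\ple\mathcal D(f)$ for every $f$ on $\sT_{n,g}$. A flip carries a uniform root to a uniform root, so Jensen's inequality gives $\mathcal D(\E[f\mid T])\leq\mathcal D(f)$. Therefore $\Var f\leq(n^C+1/\bar\gamma_{n,g})\mathcal D(f)$.
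\end{proof}

From now on triangulations are unrooted.

\subsection{Weighted triangulations}

Number the vertices of $T$ from $1$ to $v$ and give each edge a weight $\ell_e>0$. Let $\ell_{i,1},\ell_{i,2},\dots$ be the weights in cyclic order around vertex $i$, a loop appearing twice. The \emph{perimeter} of $i$ is $p_i=\sum_a\ell_{i,a}$. In the dual cubic map, the $\ell_e$ are edge lengths and the $p_i$ are the perimeters of the faces.

Choose a corner at $i$, add $s/2$ to the weights of its two sides and subtract $s/2$ from the opposite side. This adds $s$ to $p_i$ and leaves the other perimeters unchanged. In particular the linear map $\ell\mapsto p$ is onto. The weights on $T$ with given perimeters $p$ form a \emph{cell}, which is empty or an open polytope of dimension $2N$. We define a measure $\vol_p$ on the union of the cells by $\prod d\ell_e=d\vol_p\prod dp_i$, counting each vertex-numbered triangulation with the inverse of its number of automorphisms. Let $V(p)$ be its total mass and $\mu_p=\vol_p/V(p)$.

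Sample $T$ from $\pi$, number its vertices uniformly, and let the weights be independent exponentials of rate $2$. Since $2\sum\ell_e=\sum p_i$, the perimeters have law
\begin{equation}\label{joint}
\nu(dp)\propto V(p)\,e^{-\sum p_i}\,dp,\qquad\text{and given $p$, the pair $(T,\ell)$ has law $\mu_p$.}
\end{equation}

On each cell consider the $2$-form
$$\omega=\sum_{i=1}^v\sum_{a<b}d\ell_{i,a}\wedge d\ell_{i,b}.$$
For $d=(d_1,\dots,d_v)$ with sum $N$, write $\langle\tau_d\rangle=\int_{\overline\M_{g,v}}\psi_1^{d_1}\cdots\psi_v^{d_v}$ for the usual intersection numbers, which are positive.

\begin{theorem*}[Kontsevich \cite{Kon}]
The measure $|\omega^N|$ is $\vol_p$ times a constant depending only on $g$ and $v$, and
\begin{equation}\label{kont}
\int|\omega^N|=N!\sum_{d}\langle\tau_d\rangle\prod_{i=1}^v\frac{p_i^{2d_i}}{d_i!}.
\end{equation}
\end{theorem*}

Thus $V$ is a homogeneous polynomial of degree $2N\leq n$ with nonnegative coefficients. Write $\ell_{\min}$ and $p_{\min}$ for the smallest weight and the smallest perimeter.

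\begin{lemma}\label{short}
For all $p$ and $\delta>0$ we have $\mu_p(\ell_{\min}<\delta)\leq Cn^2\delta/p_{\min}$.
\end{lemma}

\begin{proof}
We use edge removal in the dual cubic map, as in \cite{CMS}. Let $\rho(t)\,dt$ be the $\vol_p$-measure of maps with a marked edge of length in $dt$, for $t<p_{\min}$. The marked edge is not a loop, since a loop bounds a face. Remove it and smooth its endpoints. The old lengths are obtained from the new ones, the two points of attachment and $t$ by a change of variables of Jacobian $1$. There are three cases.
\begin{enumerate}
\item The edge separates distinct faces $i$ and $j$. They merge into a face of perimeter $s=p_i+p_j-2t$. One point of attachment is free and determines the other, so the contribution to $\rho(t)$ is $sV_{g,v-1}(s,\dots)$, where the dots stand for the remaining perimeters.
\item The edge has face $i$ on both sides, and neither endpoint carries a loop. The face splits in two, with perimeters $s+s'=p_i-2t$, and both points of attachment are free. The contribution is the integral over $s$ of $ss'$ times a sum of volumes and products of volumes.
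\item The edge has face $i$ on both sides, and one endpoint carries a loop bounding face $j$. Removing the loop too, we get $sV_{g,v-1}(s,\dots)$ with $s=(p_i-p_j-2t)_+$. This is at most the contribution of $\{i,j\}$ in the first case.
\end{enumerate}
Let $\rho'$ be the contribution of the first two cases, so that $\rho'\leq\rho\leq3\rho'$. Each term of $\rho'$ is a polynomial in $p_i+p_j-2t$ or $p_i-2t$, of degree at most $n$, with nonnegative coefficients. So $\rho'$ is nonincreasing, and $\rho'(t_0)\geq\rho'(0)/2$ for $t_0=p_{\min}/(4n)$. As $\int\rho\leq nV(p)$, it follows that $\rho\leq Cn^2V(p)/p_{\min}$. Integrate over $t<\delta$; the claim is trivial if $\delta\geq p_{\min}$.
\end{proof}

Set
$$\PP=[n^{-2},n^2]^v,\qquad\Theta=\{\ell_{\min}\geq n^{-5}\},$$
and call the points of $\Theta$ \emph{thick}. By Lemma~\ref{short}, $\mu_p(\ell_{\min}<2n^{-5})\leq C/n$ for $p\in\PP$. For such $p$, let $\pi_p$ be the law of $T$, without its numbering, under $\mu_p(\,\cdot\mid\Theta)$. It is a symmetric function of $p$.

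\begin{lemma}\label{overlap}
If $p,p'\in\PP$ and $\|p-p'\|_\infty\leq n^{-7}$, then $\sum_T\min(\pi_p(T),\pi_{p'}(T))\geq1/2$.
\end{lemma}

\begin{proof}
By the corner operation above, on each $T$ there is a translation of the weights, of sup norm at most $n^{-5}$, that changes $p$ into $p'$. It carries $\vol_p$ to $\vol_{p'}$ and maps $\{\ell_{\min}\geq2n^{-5}\}$ into $\Theta$. Also $V(p')\leq(1+n^{-5})^nV(p)$. The sum is therefore at least $1-C/n$.
\end{proof}

\section{From weighted triangulations to K\"ahler geometry}\label{sec:kahler}

In this section and the next we fix $p\in\PP$. Let $\Te$ and $\M$ be the Teichm\"uller space and the moduli space of Riemann surfaces of genus $g$ with $v$ numbered marked points. They have complex dimension $N$.

We recall some standard facts \cite{Gar}. Cotangent vectors at $X\in\Te$ are quadratic differentials $\phi$, holomorphic except for at most simple poles at the marked points. They pair with Beltrami coefficients by $\int\beta\phi$. The Teichm\"uller norm $\|\cdot\|_{\Te}$ is dual to $\|\phi\|_1=\int|\phi|$, and coincides with the Kobayashi norm. Any two points lie on a holomorphic isometric image of the unit disc $\D$. Finally, for any $X$, the Bers embedding identifies $\Te$ with a domain in a normed space, with $X$ at the origin, that contains the unit ball $\B$ and is contained in $3\B$.

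\subsection{Strebel differentials and Kontsevich's form}

We use the following form of Strebel's theory \cite{Str,HM,Loo,Zvo}. Among all systems of disjoint discs $D_i\subset X$ centred at the marked points, with conformal radii $r_i$, exactly one maximises
$$U=\frac1{2\pi}\sum_ip_i^2\log r_i.$$
There is a meromorphic quadratic differential $q$, depending continuously on $X$, for which each punctured $D_i$ is a half-infinite cylinder
$$\{z=x+iy:\ x\in\mathbb R/p_i\mathbb Z,\ y>0\},\qquad q=dz^2 .$$
The complement of the discs is a metric graph whose vertices are the zeros of $q$. Its dual is a weighted system of arcs with perimeters $p$, cutting the surface into polygons. We view it as a triangulation in which some weights may vanish. This gives a homeomorphism from $\Te$ to the space of such systems, equivariant under the mapping class group. Its inverse is real-analytic on each set where the system of arcs is constant.

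The cells of Section~\ref{sec:tri} thus become open subsets of $\Te$ or $\M$, whose complement is Lebesgue-null. We order the edges around each vertex in the direction of increasing $x$.

Let $Y$ be the quotient of $\Te$ by a torsion-free normal subgroup of finite index of the mapping class group, such as the level $3$ subgroup. It is a smooth quasi-projective variety. Choose a smooth projective compactification $\overline Y$ such that $Y\to\M$ extends to a morphism from $\overline Y$ to the Deligne--Mumford space $\overline\M$. We regard functions on $\M$ as functions on $Y$ and $\Te$, and also write $\mu_p$ for the normalised lift of $\mu_p$ to $Y$.

The ingredients of the next proposition are classical: the period computation of \cite{HM}, Gardiner's variational formula \cite{Gar}, and Kontsevich's connection form \cite{Kon}. See also \cite{BK} for the homological description of $\omega$. We give a proof because we need regularity across the boundaries of the cells.

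\begin{proposition}\label{kahler}
On each cell $\omega$ is a K\"ahler form, and the dual norm of a cotangent vector is given by $|\phi|_\omega^2=c\int|\phi|^2/|q|$. On $\Te$ it has local potentials of class $C^{1,1}$. It extends to a closed positive $(1,1)$-current on $\overline Y$ with bounded local potentials, and $\mu_p=\omega^N/\int\omega^N$.
\end{proposition}

\begin{proof}
\emph{Positivity on a cell.} Here $q$ has $4g-4+2v$ simple zeros. Let $\hat X$ be the compact double cover on which $\alpha=\sqrt q$ is single valued. It has genus $4g-3+v$, so the odd part of $H^1(\hat X,\mathbb R)$ has dimension $2N$. The map $\phi\mapsto\phi/\alpha$ is an isomorphism from the cotangent space to the odd holomorphic $1$-forms.

Let $x_{i,a}$ be the abscissas of the corners on the boundary of the $i$-th cylinder. A tangent vector $\xi=(\dot\ell_e)$ to the cell moves them at speeds satisfying $\dot x_{i,a+1}-\dot x_{i,a}=\dot\ell_{i,a}$. Realise this motion by $z\mapsto z+th(z)$, where $h$ is real and smooth, vanishes for large $y$, does not depend on $y$ for small $y$, and equals $\dot x_{i,a}$ near the corresponding corner. Along each edge we interpolate with a fixed profile whose derivative is symmetric about the midpoint, so that the two sides of the edge match.

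The Beltrami coefficient of $\xi$ is $\beta=\partial_{\bar z}h$. The forms $\pm dh$ glue to an odd closed real form $\eta$ on $\hat X$, whose integral along a lift of $e$ is $\pm\dot\ell_e$. Hence $\xi\mapsto[\eta]$ is injective, and so is an isomorphism onto the odd real cohomology. Direct computation and Stokes' formula give
\begin{equation}\label{periods}
\int_X\beta\phi=\frac i4\int_{\hat X}\frac\phi\alpha\wedge\eta,\qquad
\int_{\hat X}\eta\wedge\eta'=2\sum_i\oint_{\partial D_i}h\,dh'=\omega(\xi,\xi').
\end{equation}
Replace $\eta$ by its harmonic representative. The first formula shows that the weights are smooth coordinates on the cell, and that $\xi\mapsto\eta^{0,1}$ is complex linear. The second then shows that $\omega$ has type $(1,1)$ and that
\begin{equation}\label{hodge}
|\xi|_\omega^2:=\omega(\xi,i\xi)=\|\eta\|_{L^2(\hat X)}^2 .
\end{equation}
The formula for $|\phi|_\omega$ follows by duality.

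\emph{The potential.} Conformal radii are measured against nonzero tangent vectors at the marked points. So $U$ is a function on the complex manifold $\widetilde\Te$ of surfaces equipped with such vectors. Rescaling the vectors changes $U$ by a pluriharmonic function, so $dd^cU$ descends to $\Te$.

Let $X$ be arbitrary, and let $|\beta|\leq1/2$ vanish near the marked points. In the conformal structure $X^\beta$, the energy densities of $dx$ and $dy$ are
$$e_-=\frac{|1-\beta|^2}{1-|\beta|^2}\qquad\text{and}\qquad e_+=\frac{|1+\beta|^2}{1-|\beta|^2}.$$
Normalise the tangent vectors so that all $r_i=1$ on $X$, and truncate the cylinders at heights $H_i\to\infty$. Any system of discs on $X^\beta$, with radii $r_i'$, is cut down to annuli of moduli $m_i$, and
$$\sum p_i^2m_i-\sum p_iH_i\longrightarrow\frac1{2\pi}\sum p_i^2\log r_i' .$$
Every loop around the $i$-th marked point has $\int|dx|\geq p_i$. The length--area inequality therefore gives $\sum p_i^2m_i\leq\int e_-$, the integral being over the truncated surface. For the original discs $D_i$, Dirichlet's principle applied to $y$ gives
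$$p_i^2m_i\geq\frac{(p_iH_i)^2}{\int e_+}\geq2p_iH_i-\int e_+,$$
now integrating over the $i$-th truncated cylinder. Hence $U(X^\beta)-U(X)$ lies between $-\int(e_+-1)$ and $\int(e_--1)$, so that
\begin{equation}\label{taylor}
\Big|U(X^\beta)-U(X)+2\operatorname{Re}\int\beta q\Big|\leq C\int|\beta|^2|q| .
\end{equation}
Finite-dimensional families of such $\beta$ give holomorphic charts of $\widetilde\Te$. In such a chart, \eqref{taylor} is a two-sided quadratic Taylor bound, locally uniform in the base point. Thus $U$ is $C^{1,1}$.

Above a cell, restrict to the real submanifold where all $r_i=1$. It has coordinates $x_{i,a}$, and it submerses onto the cell. By \eqref{taylor}, $d^cU(\xi)$ is a fixed nonzero multiple of
$$\operatorname{Im}\int\beta q=\frac12\int\partial_yh\,dx\,dy=-\frac14\sum_{i,a}\ell_{i,a}(\dot x_{i,a}+\dot x_{i,a+1}).$$
The exterior derivative of this $1$-form is $\frac12\sum dx_{i,a}\wedge dx_{i,a+1}=\frac12\omega$. So a fixed multiple of $U$ is a potential for $\omega$ on the cells. Since it is $C^{1,1}$, it is a plurisubharmonic potential for $\omega$ everywhere.

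\emph{The boundary.} Let $\rho_i$ be the conformal radius defined by the covering of the punctured surface by $\D\setminus\{0\}$ associated with the $i$-th cusp. The Schwarz lemma gives $r_i\leq\rho_i$. The cusp regions bounded by horocycles of length $1$ are embedded and disjoint, and have radii $e^{-2\pi}\rho_i$. By maximality,
$$\Big|U-\frac1{2\pi}\sum p_i^2\log\rho_i\Big|\leq\sum p_i^2.$$
The $\rho_i$ define Hermitian metrics on the tangent lines at the marked points, and these extend continuously to $\overline\M$ \cite{Wol}. So in local holomorphic frames our potentials are bounded near $\overline Y\setminus Y$, and they extend across it as bounded plurisubharmonic functions. The measure $\omega^N$ does not charge $\overline Y\setminus Y$. On $Y$ it is the pointwise power of $\omega$, which is proportional to $\mu_p$ by Kontsevich's theorem.
\end{proof}

\subsection{Comparing norms and approximating test functions}

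\begin{lemma}\label{norms}
On every cell,
$$|\xi|_\omega^2\leq n^6\|\xi\|_{\Te}^2\qquad\text{and}\qquad|d\ell_e|_\omega\leq C\log(2\ell_e/\ell_{\min}).$$
\end{lemma}

\begin{proof}
In the uniformising coordinate $\zeta\in\D$ of $D_i$ we have $|q|=p_i^2/(2\pi|\zeta|)^2$ and $\phi=k(\zeta)\zeta^{-1}d\zeta^2$, with $k$ holomorphic. By the mean value and Cauchy--Schwarz inequalities,
$$\int_{D_i}|\phi|\leq C\|k\|_{L^2(\D)}\leq Cp_i\Big(\int_{D_i}\frac{|\phi|^2}{|q|}\Big)^{1/2}.$$
Hence $\|\phi\|_1^2\leq C\sum p_i^2\,|\phi|_\omega^2\leq n^6|\phi|_\omega^2$. The first claim is the dual inequality.

For the second, by \eqref{hodge} we must bound the integral along a lift of $e$ of an odd harmonic form $\eta$ of norm $1$. A point of $e$ at distance $s$ from the nearer endpoint is the centre of an embedded flat disc of radius $s$, so $|\eta|\leq C/s$ there. The ball of radius $\ell_{\min}/2$ around an endpoint lifts to a conformal disc. On it $\eta$ is the differential of a harmonic function of energy at most $1$, whose oscillation on the ball of radius $\ell_{\min}/4$ is at most $C$. Adding these contributions gives the claim.
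\end{proof}

With $\omega^N$ integrated over $\overline Y$, set
$$\En(f,f')=\frac{N\int df\wedge d^cf'\wedge\omega^{N-1}}{\int\omega^N},\qquad\En(f)=\En(f,f).$$
For smooth $f$ this is $c\int|df|_\omega^2\,d\mu_p$, and we use the same formula for functions that are Lipschitz on the cells.

\begin{lemma}\label{approx}
The following holds for almost every $p\in\PP$. Let $F:\M\to[0,1]$ be continuous, and Lipschitz in the weights on every cell. Then there are smooth functions $F_j\geq0$, compactly supported in $Y$, such that $F_j\to F$ in $L^1(\mu_p)$ and $\limsup\En(F_j)\leq\En(F)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $n$, $p$ and $F$. Let $\lambda_1\leq\lambda_2$ be the two smallest weights, counting zeros. If a nontrivial combination of two weights is constant on a cell, it is a nonzero linear function of $p$. So, for $p$ outside finitely many hyperplanes, $(\lambda_1,\lambda_2)$ has a bounded density near the origin under $\mu_p$.

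Let $\chi$ be $\log(\lambda_2/\epsilon^2)/\log(1/\epsilon)$, truncated to $[0,1]$. Its support is compact, because removing one arc from a triangulation, while keeping all perimeters positive, merges two triangles into a quadrilateral. By Lemma~\ref{norms},
$$\En(\chi)\leq\frac C{\log^2(1/\epsilon)}\int_{\epsilon^2}^\epsilon\frac{dt}{t^2}\int_0^t\log^2(2t/s)\,ds\longrightarrow0\qquad(\epsilon\to0).$$
It is therefore enough to approximate $G=F\chi$ for fixed $\epsilon$. Since $\omega$ has locally bounded coefficients, mollification does this as soon as $G\in W^{1,2}_{\rm loc}$ in holomorphic coordinates.

This is clear inside the cells. At any other point of the support of $\chi$, exactly one weight vanishes, and $q$ has one double zero and otherwise simple zeros. At nearby points of the cells, the double zero splits into zeros $z_1,z_2$ whose flat distance lies between $\lambda_1$ and $C|z_1-z_2|^2$. Consequently
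$$\int\frac{|\phi|^2}{|q|}\leq C\log\frac1{|z_1-z_2|}\,\|\phi\|_1^2\leq C\log\frac1{\lambda_1}\,\|\phi\|_1^2 .$$
Locally, then, $\Leb\leq C\log^N(1/\lambda_1)\,\mu_p$. By Lemma~\ref{norms}, the Euclidean gradient of $G$ is at most $C|dG|_\omega\leq C\log(1/\lambda_1)$. All powers of $\log(1/\lambda_1)$ are $\mu_p$-integrable, so this gradient is locally in $L^2(\Leb)$.

Finally, the complement of the cells is a countable union of smooth images of manifolds of dimension less than $2N$. Almost every line parallel to a coordinate axis meets it in a countable set. On almost every such line $G$ is continuous, locally Lipschitz off a closed countable set, and has an integrable derivative; it is thus absolutely continuous. This proves that $G\in W^{1,2}_{\rm loc}$.
\end{proof}

\section{Isoperimetry at fixed perimeters}\label{sec:iso}

A function $u$ is \emph{$\omega$-psh} if adding a local potential of $\omega$ to it gives a plurisubharmonic function. We first show that such a function cannot take very different orders of magnitude on $\Theta$. We then construct one that would do so if $\mu_p$ had a bottleneck.

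\subsection{Plurisubharmonic functions on the thick part}

\begin{theorem*}[Rafi and Tao {\cite[Theorem A]{RT}}]
For $\epsilon$ below the Margulis constant, the set of surfaces in $\M$ with hyperbolic systole at least $\epsilon$ has Teichm\"uller diameter at most $C\log((g+v)/\epsilon)$. Here the marked points are numbered, and $C$ is absolute.
\end{theorem*}

\begin{lemma}\label{skoda}
Let $u\leq0$ be a bounded $\omega$-psh function on $\Te$, invariant under the mapping class group, with $u\geq-1$ at some thick point. Then, for all $\lambda>0$,
$$\mu_p\big(\Theta\cap\{u\leq-\lambda\}\big)\leq\exp\big(n^C-\lambda n^{-C}\big).$$
\end{lemma}

\begin{proof}
\emph{The diameter of $\Theta$.} On a thick surface, use the flat metric on the parts $y\leq1$ of the cylinders and the zero metric elsewhere. Its area is at most $n^3$. An essential non-peripheral closed curve either projects to a nontrivial cycle of the graph or runs from $y=0$ to $y=1$, so it has length at least $n^{-5}$. Every annulus around such a curve thus has modulus at most $n^{13}$, and the collar lemma shows that the systole is at least $n^{-14}$. By the theorem above, $\Theta\subset\M$ has diameter at most $C\log n$.

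\emph{Restriction to discs.} Let $f:\D\to\Te$ be holomorphic and $0<r<1$. Then
\begin{equation}\label{disc}
\tilde u(z)=u(f(z))+n^7\log\frac{1-r^2}{1-|z|^2}
\end{equation}
is subharmonic on $\{|z|<r\}$, and $\tilde u\leq u\circ f\leq0$ there. This follows from Lemma~\ref{norms}, because $f$ does not increase the Kobayashi norm. Although the lemma bounds $\omega$ only almost everywhere, the norm $\|\cdot\|_{\Te}$ is continuous, so mollifying the potentials shows that the bound holds along every disc.

\emph{Spreading the lower bound.} Let $X_0$ be thick with $u(X_0)\geq-1$, and let $X$ be any thick point. After applying a mapping class, there is a disc with $f(0)=X_0$ and $f(w)=X$, where $1-|w|\geq n^{-C}$. Take $r=(1+|w|)/2$, so that $\tilde u(0)\geq-n^C$. Let $K$ be the closed disc of centre $w$ and radius $(1-|w|)/100$. Its harmonic measure from $0$ in $\{|z|<r\}$ is at least $c(1-|w|)$, as one sees by comparison with the Green function with pole at $w$. The maximum principle gives
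$$\tilde u(0)\leq c(1-|w|)\max_K\tilde u.$$
Hence some $X'$ within Teichm\"uller distance $1/20$ of $X$ has $u(X')\geq-n^C$.

\emph{The measure of one ball.} Use the Bers embedding centred at $X'$. Since $\Te\subset3\B$, the Teichm\"uller ball of radius $1/20$ around $X$ lies in $0.3\B$. Apply \eqref{disc} with $r=0.6$ to the discs $z\mapsto z\xi$, where $\xi\in\partial\B$. There is $m=n^C$ with $\tilde u(0)>-m$ on all of them.

A subharmonic function $\psi<1$ on $\D$ with $\psi(0)=0$ satisfies $\int_{|z|<1/2}e^{-\psi}\leq C$ \cite[Proposition 4.4.5]{Hor}. Applied to $(\tilde u-\tilde u(0))/m$, this shows that the part of $\{|z|<0.3\}$ where $u\leq-\lambda$ has area at most $Ce^{-\lambda/m}$. Integrating over complex lines through the origin gives
$$\Leb\big(0.3\B\cap\{u\leq-\lambda\}\big)\leq CNe^{-\lambda/m}\Leb(\B).$$
On $0.3\B$ the Teichm\"uller norm is at most twice the norm of the ambient space. By Lemma~\ref{norms}, we therefore have $\omega^N\leq(Cn^6)^N\Leb/\Leb(\B)$ there. The term $d=(N,0,\dots,0)$ in \eqref{kont}, for which $\langle\tau_d\rangle=1/(24^gg!)$, shows that $\int_\M\omega^N\geq e^{-n^2}$. So the points within distance $1/20$ of $X$ where $u\leq-\lambda$ have $\mu_p$-measure at most $\exp(n^C-\lambda/m)$.

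\emph{Covering.} If corresponding weights of two points of a cell differ by factors at most $1.01$, stretching the half-strips above the edges horizontally gives a $1.01$-quasiconformal map between the surfaces. Thick weights lie in $[n^{-5},n^2]$, and there are at most $(2n)!\,v!$ cells. So $\Theta$ is covered by $e^{n^C}$ balls of radius $1/20$ with thick centres, and a union bound finishes the proof.
\end{proof}

\subsection{The Monge--Amp\`ere equation}

We need three facts from pluripotential theory. They hold for any closed positive $(1,1)$-current $\omega$ with bounded local potentials and $\int\omega^N>0$ on a compact K\"ahler manifold of dimension $N$.

\begin{itemize}
\item[(i)] For bounded $\omega$-psh $u$, we have $\int(\omega+dd^cu)^N=\int\omega^N$. The form $\En$ is defined, symmetric and nonnegative on differences of bounded quasi-plurisubharmonic functions. For such a function $f$,
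$$\int f\,\Delta u=-\En(f,u),\qquad\text{where }\ \Delta u=\frac{N\,dd^cu\wedge\omega^{N-1}}{\int\omega^N}.$$
This is Bedford--Taylor theory; see \cite{GZ}.
\item[(ii)] For $M>0$ and Borel $h$ with values in $[0,1]$, there is a unique bounded $\omega$-psh $u$ with $(\omega+dd^cu)^N=e^{u/M+h}\omega^N$, and it satisfies $-M\leq u\leq0$. Existence and uniqueness for non-pluripolar right-hand sides are proved in \cite[Section 4]{DDL}, following \cite{BBGZ}. The bounds come from the comparison principle, since $-M$ is a subsolution and $0$ is a supersolution.
\item[(iii)] If $u$ is bounded and $\omega$-psh, and $(\omega+dd^cu)^N=e^w\omega^N$, then $(\omega+dd^cu)\wedge\omega^{N-1}\geq e^{w/N}\omega^N$ \cite{Din}. For smooth forms this is the inequality between the arithmetic and geometric means.
\end{itemize}

\begin{proposition}\label{iso}
The following holds for almost every $p\in\PP$. For every Borel set $S\subset\M$ and every $F$ as in Lemma~\ref{approx},
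$$\min\big(\mu_p(S\cap\Theta),\mu_p(S^c\cap\Theta)\big)\leq e^{-n^2}+n^C\Big(\int|F-\one_S|\,d\mu_p+\En(F)\Big).$$
\end{proposition}

\begin{proof}
Replacing $(S,F)$ by $(S^c,1-F)$ if necessary, assume that the minimum is $a=\mu_p(S\cap\Theta)$. Let $M$ be a power of $n$, to be chosen below. Use (ii) on $\overline Y$ to solve
$$(\omega+dd^cu)^N=e^w\omega^N,\qquad w=u/M+\one_S .$$
The composition of $u$ with a deck transformation of $Y\to\M$ is bounded and $\omega$-psh, so it extends to $\overline Y$ and solves the same equation. By uniqueness, $u$ descends to $\M$.

We have $0\leq w\leq1$ on $S$ and $-1\leq w\leq0$ on $S^c$. Set $I=\int_Sw\,d\mu_p$. Since $\int e^wd\mu_p=1$ by (i),
\begin{equation}\label{balance}
\int_{S^c}|w|\,d\mu_p\leq\frac e{e-1}\int_{S^c}(1-e^w)\,d\mu_p=\frac e{e-1}\int_S(e^w-1)\,d\mu_p\leq3I .
\end{equation}
By (iii),
\begin{equation}\label{lap}
\Delta u\geq N(e^{w/N}-1)\mu_p\geq w\,\mu_p .
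\end{equation}
Integrating \eqref{lap} against $u+M$, which takes values in $[0,M]$, and using \eqref{balance} gives
$$\En(u)=-\int(u+M)\,\Delta u\leq3MI.$$
Now integrate \eqref{lap} against the functions $F_j$ of Lemma~\ref{approx}, apply the Cauchy--Schwarz inequality and let $j\to\infty$. We obtain
$$I-\int|F-\one_S|\,d\mu_p\leq\int Fw\,d\mu_p\leq\sqrt{3MI\,\En(F)},$$
whence
$$I\leq2\int|F-\one_S|\,d\mu_p+3M\En(F).$$
If $a\leq3MI$, this proves the proposition.

Suppose instead that $a>3MI$. By \eqref{balance},
$$\int_{S^c\cap\Theta}|u|\,d\mu_p\leq3MI<a\leq\mu_p(S^c\cap\Theta),$$
so $u\geq-1$ at some thick point. On the other hand, $\mu_p(S\cap\{w\geq1/2\})\leq2I\leq a/2$. Thus $u\leq-M/2$ on a subset of $S\cap\Theta$ of measure at least $a/2$. Lemma~\ref{skoda} gives $a\leq2\exp(n^C-Mn^{-C}/2)$, with $C$ independent of $M$. This is at most $e^{-n^2}$ once $M$ is a large enough power of $n$.
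\end{proof}

\section{Moving the perimeters}\label{sec:per}

We now show that conditioning on the perimeters retains a polynomial fraction of the variance of any function of the triangulation.

\begin{proposition}\label{per}
For every function $f$ on triangulations,
$$\Var_\pi f\ple\int_\PP\Var_{\pi_p}f\;\nu(dp).$$
\end{proposition}

We replace $\nu$ by an explicit mixture, and then remove the variables of the mixture in four stages. All four use the same lemma.

\subsection{Canonical paths for mixtures}

Call a nonnegative sequence $w$ \emph{almost log-concave} if $w(x)w(y)\ple w(z)w(x+y-z)$ whenever $z$ lies between $x$ and $y$. This holds for log-concave sequences with interval support and for sequences comparable to a constant, and it is preserved by products.

We also use an elementary inequality. If $\sigma,\sigma'$ are probability measures and $\kappa$ is a measure with $\kappa\leq a\sigma$ and $\kappa\leq a'\sigma'$, then
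\begin{equation}\label{two}
\kappa(1)\,(\sigma f-\sigma'f)^2\leq2a\Var_\sigma f+2a'\Var_{\sigma'}f .
\end{equation}
To see this, integrate $(\sigma f-\sigma'f)^2\leq2(f-\sigma f)^2+2(f-\sigma'f)^2$ against $\kappa$.

The next lemma combines the decomposition method of \cite{MR}, the complementary encoding of \cite{JS} and the mountain climbing argument of \cite{GPY}. The exponent in its conclusion depends only on those in its hypotheses.

\begin{lemma}\label{mix}
Let $r,m\leq n^C$. Let $W(x)\propto\prod_{i=1}^rw_i(x_i)$ be a probability measure on $\{x\in\mathbb Z_{\geq0}^r:\sum x_i=m\}$, with each $w_i$ almost log-concave. Write $x\sim x'$ if $x'$ is obtained by moving one unit from one coordinate to another. Let $\sigma_x$ be probability measures on triangulations such that
\begin{equation}\label{cond}
\sum_T\min\big(W(x)\sigma_x(T),W(x')\sigma_{x'}(T)\big)\pge\min\big(W(x),W(x')\big)\qquad\text{whenever }x\sim x'.
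\end{equation}
Then the mixture $\sigma=\sum_xW(x)\sigma_x$ satisfies $\Var_\sigma f\ple\sum_xW(x)\Var_{\sigma_x}f$.
\end{lemma}

By adding a coordinate of constant weight, we may also apply the lemma to product measures on boxes of polynomial side length.

\begin{proof}
Given $x\neq y$, write a cyclic word consisting, for $i=1,\dots,r$ in turn, of $|y_i-x_i|$ letters equal to the sign of $y_i-x_i$. Its partial sums form a closed walk with steps $\pm1$. Cut the cycle at a maximum and at a minimum, obtaining two walks from the maximum to the minimum.

Consider the pairs of positions, one on each walk, that have equal height. Join two pairs if both positions move by one step. The pair of starting points and the pair of endpoints have degree $1$, and every other pair has even degree. These two pairs are therefore joined by a simple path, of length at most $Cm^2$.

Each pair on the path bounds an arc of the cycle through the chosen maximum, whose letters sum to zero. Applying these letters to $x$ gives a state $z$. The states so obtained go from $x$ to $y$, and consecutive ones are equal or adjacent. Each $z_i$ lies between $x_i$ and $y_i$, and equals one of them for all but at most two indices. With $\bar z=x+y-z$, we thus have
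$$W(x)W(y)\ple W(z)W(\bar z).$$
The pair $(x,y)$ is determined by $z$, $\bar z$, the cyclic interval of coordinates met by the arc, and the values of $x$ at the two ends of this interval. So the pairs whose path visits $z$ have total weight $\ple W(z)$. Applying this at both ends of an edge, and using the Cauchy--Schwarz inequality along the paths, gives
$$\Var_Wh\ple\sum_{z\sim z'}\min\big(W(z),W(z')\big)\big(h(z)-h(z')\big)^2$$
for every $h$. Take $h(z)=\sigma_zf$. By \eqref{two} and \eqref{cond}, the right-hand side is $\ple\sum_zW(z)\Var_{\sigma_z}f$. The law of total variance concludes the proof.
\end{proof}

\subsection{An explicit version of the law of the perimeters}

By \eqref{joint} and \eqref{kont}, $\nu$ is the mixture, with weights proportional to $\langle\tau_d\rangle\prod(2d_i-1)!!$, of the products of Gamma distributions with shapes $2d_i+1$. Each of these products gives $\PP$ mass at least $1/2$. Let $\Gamma_d$ be the product conditioned on $\PP$. Changing a bounded number of the $d_i$ by one changes the density of $\Gamma_d$ to a comparable one.

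\begin{theorem*}[Guo, Yang and Zagier {\cite[Theorem 1]{GYZ}}]
Uniformly over $k\geq1$ and $a_1,\dots,a_k\geq1$ with $\sum a_i=3g-3+k$, as $g\to\infty$,
$$\frac{4^g\prod_i(2a_i+1)!!}{3^{2g-2+k}(2g-3+k)!}\,\langle\tau_a\rangle=\frac1\pi+O\Big(\frac1g\Big).$$
\end{theorem*}

By the dilaton equation the left-hand side is unchanged when an entry $1$ is appended to $a$. It therefore takes finitely many values for each $g\geq1$, all positive. Hence it lies between two absolute positive constants for all $g\geq1$.

Entries equal to zero are handled by the string equation, as in \cite{IZ}. Suppose $g\geq1$. Let $P_v(x)=\sum_d\langle\tau_d\rangle x^d$, and let $P_v^+$ be the sum of the terms with all $d_i\geq1$. Then
\begin{equation}\label{string}
P_v(x)=P_v^+(x)+\sum_{\emptyset\neq I\subsetneq\{1,\dots,v\}}\Big(\sum_{i\in I}x_i\Big)\Big(\sum_{i=1}^vx_i\Big)^{v-|I|-1}P^+_{|I|}(x_i:i\in I).
\end{equation}
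Indeed, every monomial in the sum over $I$ omits a variable, so both sides have the same terms with all exponents positive. Both sides are symmetric and satisfy the string equation $P_v(x_1,\dots,x_{v-1},0)=(x_1+\dots+x_{v-1})P_{v-1}$. They agree for $v=1$, and hence for all $v$ by induction.

Consider triples $(k,a,j)$, with $1\leq k\leq v$ and $a,j\in\mathbb Z_{\geq0}^v$, such that
$$a_i\geq1\iff i\leq k,\qquad\sum a_i=3g-3+k,\qquad\sum j_i=v-k .$$
Give them the probabilities
\begin{equation}\label{weights}
W(k,a,j)\propto\binom vk3^k(2g-3+k)!\,(v-k)!\prod_{i=1}^v\frac{(2a_i+2j_i-1)!!}{(2a_i+1)!!\,j_i!},
\end{equation}
and set $\hat\nu=\sum W(k,a,j)\,\Gamma_{a+j}$.

If $g=0$, then $\langle\tau_d\rangle=(v-3)!/\prod d_i!$. In that case we take $k=0$, $a=0$, $\sum j_i=v-3$ and $W(j)\propto\prod(2j_i-1)!!/j_i!$.

\begin{lemma}\label{explicit}
On $\PP$, the symmetrisation of $\hat\nu$ has a density comparable to that of $\nu$.
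\end{lemma}

\begin{proof}
This is immediate for $g=0$. For $g\geq1$, expand \eqref{string}, using symmetry to take $I=\{1,\dots,k\}$. For $k<v$, the coefficient of $x^j$ in $(\sum_{i\leq k}x_i)(\sum_ix_i)^{v-k-1}$ is
$$\theta\,\frac{(v-k)!}{\prod j_i!},\qquad\theta=\frac{j_1+\dots+j_k}{v-k};$$
for $k=v$ put $\theta=1$. By the theorem above, on $\PP$ the measure $\nu$ is within constant factors of a multiple of the symmetrisation of $\sum\theta\,W(k,a,j)\Gamma_{a+j}$.

We have $\theta\leq1$, and $\theta\geq1/n$ unless $\theta=0$. From a term with $\theta=0$, move one unit of $j$ to the first coordinate. This gives a term with $\theta>0$ and comparable $W\Gamma_{a+j}$, and the correspondence is at most $v$-to-one. So dropping $\theta$ changes the density by a polynomial factor at most. As $\nu(\PP)\geq1/2$, the normalising constants are comparable too.
\end{proof}

\begin{lemma}\label{concave}
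Under $W$, the conditional law of $j$ given $(k,a)$, and that of $(a_i-1)_{i\leq k}$ given $k$, have the form required in Lemma~\ref{mix}. The law of $k$ is almost log-concave.
\end{lemma}

\begin{proof}
The $i$-th factor of the product in \eqref{weights} equals
$$\frac{2^{j_i}}{2a_i+1}\binom{a_i+j_i-1/2}{j_i}.$$
The binomial coefficient is log-concave in $j_i$ if $a_i\geq1$, and lies in $[1/(2j_i+1),1]$ if $a_i=0$. This proves the claim for $j$, and the case $g=0$.

Let $A=\sum(a_i+\frac12)=3g-3+k+v/2$, so that $A+v-k=n/2$. By Vandermonde's identity, the product of the binomial coefficients sums over $j$ to $\Gamma(n/2)/(\Gamma(A)(v-k)!)$, which depends on $a$ only through $k$. Given $k$, the numbers $b_i=a_i-1$, $i\leq k$, thus have sum $m=3g-3$ and weight $\prod(2b_i+3)^{-1}$. Each factor is comparable to a constant, which proves the second claim.

Let $Z_k$ be the total weight of these $b$. Then
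$$W(k)\propto\Big(\frac32\Big)^k\,\frac{(2g-3+k)!}{k!}\cdot\frac1{(v-k)!\,\Gamma(3g-3+k+v/2)}\cdot Z_k .$$
The ratio $(2g-3+k)!/k!$ is log-concave for $g\geq2$ and equals $1/k$ for $g=1$. The next factor is log-concave. It remains to show that $Z_{k}Z_{k'}\ple Z_{l}Z_{l'}$ when $k\leq l\leq l'\leq k'$ and $k+k'=l+l'$.

Encode $b$ as a word with $m$ stars and $k-1$ bars, and $b'$ as a word with $m$ stars and $k'-1$ bars. Concatenate the two words into a cycle and slide a window of length $m+l-1$ around it. A window containing the first word has at least $m$ stars, and a window inside the second has at most $m$. So some window has exactly $m$ stars. This window and its complement encode sequences counted by $Z_l$ and $Z_{l'}$. Only a bounded number of entries have changed, so the product of the weights is comparable to the original one. The map is injective once the position of the window is recorded, and the inequality follows.
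\end{proof}

\subsection{Removing the variables of the mixture}

\begin{proof}[Proof of Proposition~\ref{per}]
Set $\sigma_d=\int\pi_p\,\Gamma_d(dp)$ and $\hat\pi=\sum W(k,a,j)\,\sigma_{a+j}=\int\pi_p\,\hat\nu(dp)$.

We apply Lemma~\ref{mix} three times: to $k$, then to $a$ given $k$, then to $j$ given $(k,a)$. The hypotheses on the weights are provided by Lemma~\ref{concave}. To check \eqref{cond}, observe that each of the following changes turns $W(k,a,j)\sigma_{a+j}$ into a comparable measure:
\begin{itemize}
\item for $k<v$, increasing $k$ by one, setting $a_{k+1}=1$ and decreasing the first positive $j_i$ by one;
\item moving one unit between two of $a_1,\dots,a_k$, keeping them positive and keeping $j$ fixed;
\item moving one unit between two coordinates of $j$.
\end{itemize}
Each change is at most $v$-to-one. After summing over the inner variables, we find in each case that one of the two weighted measures in \eqref{cond} is $\ple$ the other, which implies \eqref{cond}. We conclude that
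$$\Var_{\hat\pi}f\ple\sum W(k,a,j)\Var_{\sigma_{a+j}}f .$$

For the fourth application, fix $d$ and divide $[n^{-2},n^2]$ into $n^{10}$ equal intervals, so that $\PP$ is divided into cubes. Gamma densities of shape at least $1$ are log-concave, so the $\Gamma_d$-masses of the cubes form a product of log-concave sequences. Lemma~\ref{overlap} applies to any two points in the same cube or in touching cubes. It gives \eqref{cond} for the mixtures of $\pi_p$ over the cubes. Together with \eqref{two}, it also bounds the variance of the mixture over one cube by $C$ times the average of $\Var_{\pi_p}f$ over that cube. Hence $\Var_{\sigma_d}f\ple\int\Var_{\pi_p}f\,\Gamma_d(dp)$. By Lemma~\ref{explicit} and the symmetry of $\pi_p$ in $p$,
$$\Var_{\hat\pi}f\ple\int_\PP\Var_{\pi_p}f\;\nu(dp).$$

Finally, given any $T$, the exponential weights all lie in $[n^{-2},n/2]$ with probability at least $1/2$. On this event $p\in\PP$ and $(T,\ell)\in\Theta$. By Lemma~\ref{explicit} and \eqref{joint},
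$$\hat\pi(T)\pge\int_\PP\pi_p(T)\,\nu(dp)\geq\pi(T)/2 .$$
Therefore $\Var_\pi f\ple\Var_{\hat\pi}f$.
\end{proof}

\section{The final estimate}\label{sec:final}

Let $S$ be a nonempty proper subset of the unrooted triangulations, and let $\partial S$ be the set of triangulations outside $S$ that are one flip away from $S$. We also write $S$ for the union of the corresponding cells. It remains to find a continuous version of $\one_S$ whose energy is controlled by $\partial S$.

Let $\delta=(2n)^{-8}$. For a weighted system of arcs, put
$$\tau=\min_{T'}\ \max\{\ell_e:\ e\text{ is an arc of the system that is not in }T'\},\qquad F=(1-\tau/\delta)_+ .$$
Here $T'$ ranges over the triangulations of the marked surface whose isomorphism class is in $S$, and $\max\emptyset=0$. Arcs of weight zero do not affect $\tau$. On each closed cell, $\tau$ is a minimum of maxima of weights. So, for every $p$, the function $F$ is continuous on $\M$ and Lipschitz on the cells.

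\begin{lemma}\label{test}
We have $\displaystyle\int\Big(\int|F-\one_S|\,d\mu_p+\En(F)\Big)\nu(dp)\ple\pi(\partial S)$, where $\En$ is the energy at perimeters $p$.
\end{lemma}

\begin{proof}
By \eqref{joint} we may compute with $T\sim\pi$ and independent exponential weights. If $T\in S$, then $F=1$ on its cell. For $T\notin S$ and a set $A$ of edges, call $(T,A)$ \emph{exposed} if some triangulation in $S$ contains all the arcs of $T$ outside $A$. Then $F$ vanishes unless all the weights in $A$ are less than $\delta$ for some exposed pair $(T,A)$. For a given $A$ of size $k\geq1$, this has probability at most $(2\delta)^k$.

Almost everywhere on $\{0<F<1\}$ we have $dF=-d\ell_e/\delta$ for an edge with $\ell_e<\delta$. The second bound of Lemma~\ref{norms}, whose proof is valid for all $p$, gives $|dF|_\omega^2\leq C\delta^{-2}\log^2(2\delta/\ell_{\min})$. Given that the weights in $A$ are less than $\delta$, the expectation of this bound is at most $Cn\delta^{-2}$. The quantity in the lemma is therefore
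$$\ple\sum_{(T,A)\text{ exposed}}\pi(T)\,(2\delta)^{|A|}.$$

To bound the sum, work with labelled triangulations, on which the measure is uniform. If $(T,A)$ is exposed, then by \eqref{hatcher} a sequence of flips of edges with labels in $A$ leads from $T$ to some $T''\in\partial S$. Such flips only regroup the at most $6|A|$ oriented edges of the faces adjacent to $A$. So each $T''$ arises from at most $n^k(2n)^{6k}$ exposed pairs with $|A|=k$. The sum is at most
$$\pi(\partial S)\sum_{k\geq1}(2n)^{7k}(2\delta)^k\leq\pi(\partial S).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $p\in\PP$ we have $\mu_p(\Theta)\geq1/2$, so
$$\Var_{\pi_p}\one_S\leq2\min\big(\mu_p(S\cap\Theta),\mu_p(S^c\cap\Theta)\big).$$
Proposition~\ref{per}, Proposition~\ref{iso} and Lemma~\ref{test}, applied in this order, give
$$\pi(S)\pi(S^c)\ple\int_\PP\Var_{\pi_p}\one_S\;\nu(dp)\ple e^{-n^2}+\pi(\partial S).$$
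The set $\partial S$ is nonempty by \eqref{hatcher}, so $\pi(\partial S)\geq1/(2n)!\geq e^{-n^2}$. Hence $\pi(S)\pi(S^c)\ple\pi(\partial S)$.

From any state of $\partial S$ the chain enters $S$ in one step with probability at least $1/(3n)$. The unrooted chain thus has conductance at least $n^{-C}$. Cheeger's inequality \cite{LP} gives $\bar\gamma_{n,g}\geq n^{-C}$, and Lemma~\ref{root} gives $\gamma_{n,g}\geq n^{-C}$.

The chain holds with probability at least $1/3$, so its eigenvalues are at least $-1/3$. By the standard spectral bound \cite{LP}, its mixing time is at most $C(1+\gamma_{n,g}^{-1})\log(4|\sT_{n,g}|)$. Since $|\sT_{n,g}|\leq(2n)!$, this is at most $n^C$ after enlarging $C$.
\end{proof}

\end{document}
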